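\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\owp}{\omega_{WP}}
\newcommand{\oml}{\omega_{\ML}}
\newcommand{\mwp}{m_{WP}}
\newcommand{\mml}{m_{\ML}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title[The volume of moduli space in the Thurston metric]{The Thurston and Teichm\"uller metrics give moduli space the same volume}
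\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Holmes--Thompson volume of moduli space in Thurston's asymmetric metric: it equals the volume in the Teichm\"uller metric. The main step is to prove that the earthquake map and its infinitesimal version are symplectic, which identifies the volume density with the Mirzakhani function. We also show that Hamilton's equations for the Thurston metric define a geodesic flow almost everywhere, mixing for the Liouville measure, and we find the asymptotic volume of large balls when the surface is closed.
\end{abstract}

\maketitle

\section{Introduction}
\label{section: introduction}

Let $S$ be the oriented surface of genus $g$ with $n$ punctures, where $\xi=3g-3+n\geqslant 1$, and let $h=2\xi$ be the dimension of its Teichm\"uller space $\T$. In \cite{Th86}, Thurston compared two marked hyperbolic structures on $S$ through the least Lipschitz constant of a map between them. The logarithm of this constant is an asymmetric Finsler metric. Its distance and its norm are governed by the lengths of measured laminations:
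\begin{equation}
\label{eq: metric}
d_{Th}(X,Y)=\max_{\lambda\neq 0}\,\log\frac{\ell_\lambda(Y)}{\ell_\lambda(X)},
\qquad
\|v\|_{Th}=\max_{\lambda\neq 0}\,\frac{d_X\ell_\lambda(v)}{\ell_\lambda(X)}.
\end{equation}

A Finsler metric determines a \emph{Liouville measure} on its unit cotangent bundle. The projection of this measure to the base, suitably normalized, is the \emph{Holmes--Thompson volume}. For the Teichm\"uller metric $d_{Teich}=\frac12\log K$ these objects are well understood. The Liouville measure is a multiple of the Masur--Veech measure \cite{Mas95}, \cite{DDM14}, the geodesic flow is mixing \cite{Mas82}, \cite{Vee86}, the total Masur--Veech mass is known \cite{Mir08b}, \cite{DGZZ21}, and so is the growth of the volume of balls \cite{ABEM12}.

To our knowledge, none of the corresponding questions has been answered for the Liouville measure of the Thurston metric. Wolpert's inequality $d_{Th}\leqslant 2d_{Teich}$ \cite{Wol79} gives only the bound $\vol_{Th}\leqslant 2^h\vol_{Teich}$. The difficulty lies in the norm, which is far from smooth: its unit sphere has a flat face for each simple closed curve, and these faces make up almost all of it (\cite{Th86}, Section 10). We determine the volume of the moduli space $\M$ exactly.\footnote{Punctures are labelled, and integrals over the moduli space of the closed surface of genus two carry the usual orbifold factor $\frac12$. To avoid a case distinction we assume throughout that $(g,n)\neq(1,1)$. For both metrics, the Teichm\"uller space of the once-punctured torus is isometric to that of the four-times punctured sphere.}

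\begin{theorem}
\label{theorem: main}
The Holmes--Thompson volumes of moduli space in the Thurston metric and in the Teichm\"uller metric are equal. Their common value is
$$
\vol_{Th}(\M)=\vol_{Teich}(\M)=\frac{(3g-4+n)!}{2^{2g+2}\,(4g-4+n)!}\cdot\frac{\Vol\mathcal{Q}_{g,n}}{\pi^{3g-3+n}},
$$
where $\Vol\mathcal{Q}_{g,n}$ is the Masur--Veech volume in the normalization of \cite{DGZZ21}. For the sphere with $n$ punctures it is $(\pi/2)^{n-3}$.
\end{theorem}

This theorem rests on a statement about a single hyperbolic surface $X$. Let $e_X\colon\ML\to T_X\T$ and $E_X\colon\ML\to\T$ send a measured lamination to the infinitesimal left earthquake and to the left earthquake of $X$ along it. Let $\oml$ be Thurston's symplectic form on $\ML$, let $\owp$ be the Weil--Petersson form, and let $\mml$ and $\mwp$ be the associated measures. The \emph{Mirzakhani function}
$$
B(X)=\mml\big(\{\lambda \mid \ell_\lambda(X)\leqslant 1\}\big)
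$$
is, up to a topological constant, the leading coefficient in the count of simple closed geodesics on $X$ \cite{Mir08a}. Let $\kappa=\pi^\xi/\xi!$ be the volume of the Euclidean unit ball in $\RR^h$.

\begin{theorem}
\label{theorem: symplectic}
For every $X\in\T$, the homeomorphisms $e_X$ and $E_X$ are locally Lipschitz, pull $\owp$ back to $\oml$ almost everywhere, and preserve the symplectic volumes. Moreover,
$$
d\vol_{Th}=\frac{B}{\kappa}\,d\mwp .
$$
\end{theorem}

\begin{remark}
The closest earlier results concern shearing coordinates along one \emph{fixed} lamination, which are symplectic by the work of Papadopoulos--Penner \cite{PP93} and S\"ozen--Bonahon \cite{SB01}. In Theorem~\ref{theorem: symplectic} it is the lamination that varies. Bonahon described derivatives with respect to the lamination in terms of transverse H\"older distributions \cite{Bon97}, \cite{Bon98}. For closed surfaces, combining his description with \cite{SB01} should give another route to the identity of forms. We deduce it directly from the cosine formula.
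\end{remark}

\begin{remark}
The equality in Theorem~\ref{theorem: main} is not local. For the four-times punctured sphere, the part of $\M$ with systole less than $\varepsilon$ has volume of order $\varepsilon$ in the Teichm\"uller metric. By Theorem~\ref{theorem: symplectic} and the estimates for $B$ in \cite{AA20}, its volume in the Thurston metric has order $\varepsilon/|\log\varepsilon|$.
\end{remark}

Our next result is the analogue of the volume asymptotics of \cite{ABEM12}. Let $\Ball(X,R)=\{Y \mid d_{Th}(X,Y)\leqslant R\}$. Following Rafi and Souto \cite{RS19}, who counted orbit points in these balls, set
$$
D_X(\lambda)=\max_{\mu\neq 0}\frac{i(\lambda,\mu)}{\ell_\mu(X)},
\qquad
A(X)=\mml\big(\{\lambda \mid D_X(\lambda)\leqslant 1\}\big).
$$

\begin{theorem}
\label{theorem: balls}
Suppose that $S$ is closed. For every $X\in\T$ and $R\geqslant 0$,
\begin{equation}
\label{eq: WP ball}
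A(X)\,(e^R-1)^h\leqslant \mwp(\Ball(X,R))\leqslant A(X)\,(e^R+1)^h .
\end{equation}
Further,
$$
\lim_{R\to\infty}\frac{\vol_{Th}(\Ball(X,R))}{e^{hR}}=\frac{A(X)}{\kappa}\cdot\frac{\int_\M B^2\,d\mwp}{\int_\M B\,d\mwp}.
$$
\end{theorem}

Geodesics of the Thurston metric branch, and Rafi asked for a suitable notion of geodesic flow (\cite{Su16}, Problem 3.10). Pan and Wolf responded with two flows, both obtained by using harmonic maps to select preferred geodesics \cite{PW22}. We show that, up to a null set of covectors, the metric itself determines a flow and no selection is needed. The dual norm is only Lipschitz, so Hamilton's equations are understood as a differential inclusion (see Section~\ref{section: Hamilton}).

\begin{theorem}
\label{theorem: flow}
Every solution of Hamilton's equations on the unit cotangent bundle of the Thurston metric projects to a unit speed geodesic. Almost every unit covector is the initial value of exactly one solution defined on $\RR$. The resulting flow preserves the Liouville measure. Over $\M$ it is isomorphic, as a measure-preserving flow, to the Teichm\"uller geodesic flow, and in particular it is mixing.
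\end{theorem}

\begin{remark}
The isomorphism is given by Mirzakhani's map \cite{Mir08b}. It is known that this map takes stretch lines to Teichm\"uller geodesics, and $\mwp\times\mml$ to a multiple of the Masur--Veech measure; see also \cite{Wri18}, \cite{CF24}. What is new here is that the stretch flow and the measure $\mwp\times\mml$ are the Hamiltonian flow and the Liouville measure of the Finsler metric.
\end{remark}

The main idea is the following. By the cosine formula, $\owp(e_X(\lambda),e_X(\mu))$ is the total cosine of the angles at which $\lambda$ and $\mu$ cross. When $\mu$ is close to $\lambda$, every such angle is close to $0$ or to $\pi$. The total cosine then becomes a signed count of crossings, and this count is $\oml(\lambda,\mu)$. In Section~\ref{section: regularity} we establish enough regularity in $\lambda$ to differentiate this relation, and in Section~\ref{section: symplectic} we prove Theorem~\ref{theorem: symplectic}. Section~\ref{section: balls} treats the volume of balls, and Section~\ref{section: Hamilton} solves Hamilton's equations. In Section~\ref{section: comparison} we compare hyperbolic length with extremal length and prove Theorems~\ref{theorem: flow} and~\ref{theorem: main}.

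\section{Background}
\label{section: background}

\subsection{Notation.} Points of $\T$ are complete hyperbolic structures of finite area. We write $\Mod$ for the group of mapping classes that fix each puncture, and $\M=\T/\Mod$. A \emph{curve} is an essential simple closed curve. The letters $C$ and $c$ denote positive constants that may change from line to line, and $\Log x=\max(1,\log x)$. The measure associated with a symplectic form $\omega$ in dimension $h$ is $|\omega^\xi|/\xi!$.

\subsection{Measured laminations and train tracks.}
\label{subsection: tracks}
Our reference is \cite{PH92}. We denote by $\ML$ the space of compactly supported measured laminations, and identify it with the space of measured foliations. Weighted curves are dense in $\ML$. By a \emph{track} we mean a trivalent birecurrent train track whose complementary regions are trigons and once-punctured monogons. For a track $\tau$, let $W(\tau)$ be the $h$-dimensional space of real weights satisfying the switch conditions, with the supremum norm. Let $V(\tau)\subset\ML$ be the cone of non-negative weights. Its integral points are multicurves. For any fixed hyperbolic metric, the train paths of $\tau$ lift to uniform quasi-geodesics in the universal cover (\cite{PH92}, \S1.4 and \S1.5).

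Finitely many cones $V(\tau)$ cover $\ML$. We fix a homogeneous piecewise linear identification of $\ML$ with $\RR^h$, with finitely many pieces, and the word \emph{Lipschitz} refers to it. A map that is Lipschitz on every $V(\tau)$ is Lipschitz on $\ML$. The intersection number $i(\cdot,\cdot)$ is locally Lipschitz \cite{LS04}.

Let $N$ be a neighborhood of $\tau$ foliated by ties, and let $\widehat N\to N$ be the double cover on which the ties are co-oriented. A vector $u\in W(\tau)$ lifts to a real cycle $\widehat u$ in $\widehat N$. \emph{Thurston's symplectic form} is $\oml(u,v)=\frac12\,\widehat u\cdot\widehat v$ (\cite{PH92}, \S3.2). Thus, if $\alpha$ and $\beta$ are curves in $N$ transverse to the ties and to each other, then
\begin{equation}
\label{eq: signed count}
\oml(\alpha,\beta)=\sum_{p\in\alpha\cap\beta}\operatorname{sign}(p).
\end{equation}
Here $\operatorname{sign}(p)=\pm1$ is the orientation of the pair of tangent vectors to $\alpha$ and $\beta$ at $p$, chosen to point to the same side of the tie.

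\subsection{Generic laminations.}
\label{subsection: generic}
We call $\lambda\in\ML$ \emph{generic} if its complementary regions are ideal triangles and once-punctured monogons. Almost every $\lambda$ is generic, and generic laminations are minimal and filling. A track $\tau$ that carries a generic $\lambda$ is a \emph{chart at} $\lambda$, meaning that $\lambda$ lies in the interior of $V(\tau)$. Any sufficiently thin neighborhood of $\lambda$ collapses to such a track. Near $\lambda$, two charts differ by a linear map preserving $\oml$.

If $\mu_k\to\lambda$ in $\ML$ and $\lambda$ is generic, then the supports converge in the Hausdorff topology. Indeed, a Hausdorff limit is a compact lamination containing $\lambda$, and the complementary regions of $\lambda$ leave no room for another leaf.

\subsection{Lengths and earthquakes.} Let $e_\lambda$ be the vector field on $\T$ that generates the left earthquakes along $\lambda$. Thus $e_X(\lambda)=e_\lambda(X)$, and $t\mapsto E_X(t\lambda)$ is the trajectory of $e_\lambda$ starting at $X$. We normalize $\owp=\sum ds_j\wedge dy_j$, where $y_j$ are the Fenchel--Nielsen lengths and $s_j$ are the left twists, measured in units of length.

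\begin{theorem}[\cite{Ker83}, \cite{Ker85}, \cite{Wol83}, \cite{Th86}]
\label{theorem: earthquakes}
The following statements hold.
\begin{enumerate}
\item Each $\ell_\lambda$ is smooth on $\T$, and its derivatives of all orders are jointly continuous in $(X,\lambda)$.
\item $\owp(e_\lambda,\cdot)=d\ell_\lambda$.
\item For distinct simple closed geodesics $\alpha,\beta$ on $X$,
$$
\owp(e_\alpha(X),e_\beta(X))=\sum_{p\in\alpha\cap\beta}\cos\theta_p,
$$
where $\theta_p\in(0,\pi)$ is the angle measured counterclockwise from $\alpha$ to $\beta$.
\item The maps $e_X\colon\ML\to T_X\T$ and $E_X\colon\ML\to\T$ are homeomorphisms.
\item The covectors $d_X\log\ell_\lambda$ form the boundary of a convex neighborhood of $0$ in $T^*_X\T$.
\end{enumerate}
\end{theorem}

Part (5) is Theorem 5.1 in \cite{Th86}; see \cite{HOPP24} for the resulting duality between earthquakes and the Thurston norm. By (2) and (4), every covector at $X$ equals $d_X\ell_\lambda$ for a unique $\lambda$. By (5) and Equation~\eqref{eq: metric}, the norm dual to $\|\cdot\|_{Th}$ is
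\begin{equation}
\label{eq: conorm}
H_{Th}(d_X\ell_\lambda)=\ell_\lambda(X).
\end{equation}

\subsection{Horocyclic foliations.} Let $\lambda$ be generic, and let $\ML(\lambda)=\{\eta \mid i(\eta,\lambda)>0\}$. Joining each puncture to the spike of its monogon completes $\lambda$ to a maximal lamination. Foliating the spikes of the complementary ideal triangles by horocyclic arcs produces the \emph{horocyclic foliation} $F_\lambda(X)$. We discard its closed leaves around the cusps and regard it as a point of $\ML$.

\begin{theorem}[\cite{Th86}, Section 9; \cite{Pap91}; see also \cite{Mir08b}]
\label{theorem: horocyclic}
For generic $\lambda$, the map $F_\lambda\colon\T\to\ML(\lambda)$ is a homeomorphism. For all $\mu\in\ML$ we have $i(F_\lambda(X),\mu)\leqslant\ell_\mu(X)$, with equality when $\mu=\lambda$. The map $(X,\lambda)\mapsto F_\lambda(X)$ is Borel and $\Mod$-equivariant.
\end{theorem}

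The \emph{stretch line} through $X$ along $\lambda$ is the path $t\mapsto F_\lambda^{-1}(e^tF_\lambda(X))$, $t\in\RR$.

\subsection{Quadratic differentials.} We identify $T^*_Y\T$ with the space of integrable holomorphic quadratic differentials on $Y$, through the real part of their pairing with Beltrami differentials. The norm dual to the Teichm\"uller norm is the area $H_{Teich}(q)=\int|q|$.

\begin{theorem}[\cite{HM79}, \cite{Gar84}, \cite{GM91}, \cite{Min93}]
\label{theorem: differentials}
For $Y\in\T$ and $\lambda\in\ML$ there is a unique differential $q(Y,\lambda)$ on $Y$ with horizontal foliation $\lambda$, and $q\colon\T\times\ML\to T^*\T$ is a homeomorphism. Let $V_\lambda(Y)$ be the vertical foliation of $q(Y,\lambda)$, and let $\Ext$ denote extremal length. Then:
\begin{enumerate}
\item $H_{Teich}(q(Y,\lambda))=\Ext_\lambda(Y)=\Ext_{V_\lambda(Y)}(Y)=i(V_\lambda(Y),\lambda)$.
\item $q(Y,\lambda)=\frac12\,d_Y\Ext_\lambda$.
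\item $i(\eta,\mu)^2\leqslant\Ext_\eta(Y)\Ext_\mu(Y)$ for all $\eta,\mu\in\ML$.
\item For generic $\lambda$, the map $V_\lambda\colon\T\to\ML(\lambda)$ is a homeomorphism, and $V_\lambda^{-1}(\eta)$ is jointly continuous in $(\lambda,\eta)$.
\end{enumerate}
\end{theorem}

We record the standard consequences of period coordinates that we need.

\begin{lemma}
\label{lemma: periods}
Almost every quadratic differential has generic horizontal foliation. If $\lambda$ is generic, then in a chart at $\lambda$:
\begin{enumerate}
\item for each $\eta\in\ML(\lambda)$, the function $i(\eta,\cdot)$ is linear near $\lambda$;
\item near each point $(Y,\lambda)$, the map $q$ is a diffeomorphism and the function $\Ext$ is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
The horizontal foliation of a differential $q$ is generic exactly when $q$ has simple zeros, a simple pole at each puncture, and no horizontal saddle connection. This holds almost everywhere. Near such a differential, the class of $\sqrt q$ in the anti-invariant cohomology of the canonical double cover is a smooth coordinate. Its imaginary part is a linear train track coordinate for the horizontal foliation. The vertical foliation depends only on its real part, and the area is bilinear in the two parts. Together with Theorem~\ref{theorem: differentials}, this gives (1).

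Along a fiber of $T^*\T$, the derivative of the imaginary part sends $\phi$ to the class of $\operatorname{Im}(\phi/2\sqrt q)$. The form $\phi/\sqrt q$ is holomorphic on the compactified cover, so this class vanishes only if $\phi=0$. The inverse function theorem now gives (2).
\end{proof}

\subsection{Liouville measure and volume.}
\label{subsection: volume}
Let $\Lambda=dx\,dp$ be the canonical measure on $T^*\T$. If a Finsler metric has dual norm $H$, the \emph{Holmes--Thompson volume} of a Borel set $U\subset\T$ is
$$
\vol(U)=\kappa^{-1}\Lambda\big(\{p\in T_X^*\T \mid X\in U,\ H(p)\leqslant 1\}\big).
$$
For a Riemannian metric this is the usual volume \cite{AT04}. The \emph{Liouville measure} on $\{H=1\}$ is
$$
\Lambda^1(Z)=\Lambda(\{rp \mid p\in Z,\ 0<r\leqslant1\}),
$$
so that $\Lambda=\Lambda^1\times d(r^h)$ in polar coordinates. The Teichm\"uller flow $g^t$ multiplies the vertical foliation by $e^t$ and the horizontal foliation by $e^{-t}$. It preserves $\Lambda^1_{Teich}$ \cite{Mas95}, \cite{DDM14}, and it is mixing over $\M$ \cite{Mas82}, \cite{Vee86}.

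We will use the \emph{area formula} \cite{EG92}: for a locally Lipschitz map $\Phi$ between open subsets of $\RR^h$ and a Borel set $U$,
\begin{equation}
\label{eq: area formula}
\int_U|\det D\Phi|\,dx=\int_{\RR^h}\#\big(U\cap\Phi^{-1}(p)\big)\,dp .
\end{equation}

\section{Dependence of length on the lamination}
\label{section: regularity}

In this section we show that $\ell_\lambda$ and its differential are Lipschitz in $\lambda$, and differentiable in $\lambda$ outside a null set that does not depend on the point of $\T$. The method is to expand the length over train paths. It goes back to Thurston \cite{Th86} and Bonahon \cite{Bon97}, and we give the details because we need the uniformity.

Fix a track $\tau$. For an integral point $u\in V(\tau)$ and an oriented train path $\rho=b_1\dots b_k$, let $u(\rho)$ be the number of strands of the multicurve $u$ over the branch $b_1$ that continue along $\rho$.

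\begin{claim}
\label{claim: paths}
The function $u\mapsto u(\rho)$ extends to a homogeneous, $2k$-Lipschitz, piecewise linear function on $V(\tau)$ with finitely many pieces. For integral $u$, at most $Ck$ paths $\rho$ of length $k$ have $u(\rho)\neq0$, where $C$ depends only on $\tau$.
\end{claim}

\begin{proof}
Replace each branch $b$ by a horizontally foliated rectangle of height $u(b)$, and lay out the rectangles along $\rho$ in the plane. The $j$-th one occupies the heights $[a_j,a_j+u(b_j)]$. Here $a_1=0$, and $a_{j+1}-a_j$ is either zero or, up to sign, the weight of the third branch at the switch between $b_j$ and $b_{j+1}$. Which case occurs depends only on $\rho$. The first statement follows from the formula
$$
u(\rho)=\max\Big\{0,\ \min_j\,(a_j+u(b_j))-\max_j a_j\Big\}.
$$

Now take two adjacent strands over an oriented branch that follow different paths of length $k$. They remain adjacent until they are separated at a switch, after $j<k$ steps. The switch and the number $j$ determine the pair, since we can trace back the two strands next to the cusp of that switch. Hence the number of paths that occur is at most the number of oriented branches plus $k$ times the number of switches.
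\end{proof}

For a compact set $K\subset\T$, let $\mathcal{J}(K)$ be the Banach space of bounded sections of $\RR\oplus T^*\T$ over $K$. We regard $\ell_u$ as the element $X\mapsto(\ell_u(X),d_X\ell_u)$ of $\mathcal{J}(K)$.

\begin{proposition}
\label{proposition: expansion}
Every point of $\T$ has a compact neighborhood $K$ such that
$$
\ell_u=\sum_{k=0}^\infty P_k(u)\quad\text{in }\mathcal{J}(K),\qquad u\in V(\tau).
$$
Each $P_k\colon V(\tau)\to\mathcal{J}(K)$ is homogeneous and piecewise linear with finitely many pieces, and has Lipschitz constant at most $C(k+1)^2e^{-ck}$.
\end{proposition}

\begin{proof}
Choose $K$ so small that the points near it are represented by a smooth family of hyperbolic metrics $g_X$ on $S$ that coincide near the punctures. For $v\in T_X\T$, let $f_v(\zeta)=\frac12(\partial_vg)(\zeta,\zeta)$, a function on the unit tangent bundle of $g_X$. For $X\in K$ and $v$ of bounded norm, these functions are uniformly bounded and uniformly Lipschitz. By the first variation formula, $d_X\ell_\gamma(v)$ is the integral of $f_v$ along the closed geodesic $\gamma$.

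Let $x=(b_j)_{j\in\mathbb{Z}}$ be an oriented bi-infinite train path. Lift it to the universal cover of $X$, and let $G$ be a unit speed geodesic with the same endpoints. Let $G(t_j)$ be the point of $G$ nearest to the initial vertex of the lift of $b_j$. Define $\varphi(x)\in\mathcal{J}(K)$ by
$$
\varphi(x)(X)=\Big(t_1-t_0,\ \ v\mapsto\int_{t_0}^{t_1}f_v(G'(t))\,dt\Big).
$$
If $x$ is periodic and represents a curve $\gamma$, then the sum of $\varphi$ over the shifts of $x$ in one period telescopes to $\ell_\gamma$.

Lifted train paths are quasi-geodesics, uniformly for $X\in K$, so $\|\varphi(x)\|\leqslant C$. Suppose that $x$ and $x'$ agree for $|j|\leqslant k$. Both geodesics then pass within bounded distance of the two ends of the common subpath. They are therefore $Ce^{-ck}$-close in the unit tangent bundle near its middle, and
$$
\|\varphi(x)-\varphi(x')\|\leqslant Ce^{-ck}.
$$
Choose a bi-infinite extension of each path $b_{-k}\dots b_k$, and let $\varphi_k(x)$ be the value of $\varphi$ on the extension of the central subpath of $x$ of length $2k+1$. Put $\psi_0=\varphi_0$ and $\psi_k=\varphi_k-\varphi_{k-1}$. Then $\varphi=\sum\psi_k$, the function $\psi_k$ depends only on a path of length $2k+1$, and $\|\psi_k\|\leqslant Ce^{-ck}$. Set
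$$
P_k(u)=\frac12\sum_{|\rho|=2k+1}u(\rho)\,\psi_k(\rho).
$$
Summing $\varphi$ along the components of a multicurve $u$, each taken with both orientations, gives $\ell_u=\sum P_k(u)$.

By Claim~\ref{claim: paths}, for integral $u,u'$ the difference $P_k(u)-P_k(u')$ has at most $C(k+1)$ non-zero terms, each of norm at most $C(k+1)e^{-ck}\|u-u'\|$. Both the expansion and this estimate extend to rational weights by homogeneity, and then to $V(\tau)$ by continuity.
\end{proof}

\begin{corollary}
\label{corollary: differentiable}
For every compact $K\subset\T$, the map $\ML\to\mathcal{J}(K)$, $\lambda\mapsto\ell_\lambda$, is Lipschitz. For almost every generic $\lambda$ and every chart $\tau$ at $\lambda$, there are $C^1$ functions $\dot\ell_u$ on $\T$, linear in $u\in W(\tau)$, such that
\begin{equation}
\label{eq: derivative}
\ell_{\lambda+u}=\ell_\lambda+\dot\ell_u+o(\|u\|)\quad\text{in }\mathcal{J}(K)\text{ for every compact }K\subset\T.
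\end{equation}
\end{corollary}

\begin{proof}
The Lipschitz constants in Proposition~\ref{proposition: expansion} are summable, which gives the first statement. Cover $\T$ by the interiors of countably many sets $K$ as in that proposition. Outside countably many hyperplanes, each of the corresponding maps $P_k$ is linear near $\lambda$. The tails of the series have arbitrarily small Lipschitz constants, so the sum is differentiable at $\lambda$. Its derivative in the direction $u$ is a locally uniform $C^1$ limit of the smooth functions $(\ell_{\lambda+tu}-\ell_\lambda)/t$, hence a $C^1$ function.
\end{proof}

We denote by $\dot e_u$ the continuous vector field with $\owp(\dot e_u,\cdot)=d\dot\ell_u$. By Equation~\eqref{eq: derivative}, we have $e_{\lambda+u}=e_\lambda+\dot e_u+o(\|u\|)$ uniformly on compact sets.

\section{Earthquake maps}
\label{section: symplectic}

In this section we prove Theorem~\ref{theorem: symplectic}. We start by comparing the cosine formula with the signed count of crossings.

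\begin{lemma}
\label{lemma: cosine}
Let $X\in\T$, let $\lambda$ be generic, and fix a chart at $\lambda$. For every $\varepsilon>0$ there is a neighborhood $U$ of $\lambda$ such that for all $\mu,\nu\in U$,
$$
\big|\owp(e_\mu(X),e_\nu(X))-\oml(\mu,\nu)\big|\leqslant\varepsilon\, i(\mu,\nu).
$$
\end{lemma}

\begin{proof}
By Section~\ref{subsection: generic}, the statement does not depend on the chart. We use the chart given by a thin neighborhood $N$ of $\lambda$ in $X$, foliated by ties transverse to $\lambda$.

As $\mu\to\lambda$, the supports converge in the Hausdorff topology, and hence so do their sets of tangent lines. The line field of $\lambda$ is continuous and uniformly transverse to the ties. Given $\delta>0$, we can therefore choose an open neighborhood $U$ of $\lambda$ with two properties. First, every $\mu\in U$ lies in $N$ and is transverse to the ties. Second, wherever leaves of $\mu,\nu\in U$ cross, their tangent vectors pointing to the same side of the tie make an angle less than $\delta$.

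Suppose that $\mu=a\alpha$ and $\nu=b\beta$ are weighted simple closed geodesics in $U$, with $\alpha\neq\beta$, and let $p\in\alpha\cap\beta$. If $\operatorname{sign}(p)=1$ then $\theta_p<\delta$, and if $\operatorname{sign}(p)=-1$ then $\theta_p>\pi-\delta$. In both cases $|\cos\theta_p-\operatorname{sign}(p)|\leqslant\delta^2/2$. Summing over $p$ and using Theorem~\ref{theorem: earthquakes}(3) and Equation~\eqref{eq: signed count}, we obtain the inequality with $\varepsilon=\delta^2/2$. Such pairs are dense in $U\times U$ and all three terms are continuous, so the inequality holds on $U\times U$.
\end{proof}

\begin{proposition}
\label{proposition: brackets}
For almost every $\lambda$, the following identities hold at every point of $\T$, for all $u,v\in W(\tau)$, where $\tau$ is a chart at $\lambda$:
\begin{align}
\owp(e_\lambda,\dot e_u)&=\oml(\lambda,u), \label{eq: first bracket}\\
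\owp(\dot e_u,\dot e_v)&=\oml(u,v). \label{eq: second bracket}
\end{align}
\end{proposition}

\begin{proof}
Let $\lambda$ be a generic lamination satisfying Equation~\eqref{eq: derivative}, and fix $X\in\T$. Since $i(\lambda,\lambda)=0$ and the intersection number is locally Lipschitz, $i(\lambda,\lambda+tu)\leqslant C|t|$. Lemma~\ref{lemma: cosine} then gives
$$
\owp(e_\lambda(X),e_{\lambda+tu}(X))-\oml(\lambda,\lambda+tu)=o(t).
$$
Both forms are alternating, so dividing by $t$ proves Equation~\eqref{eq: first bracket}.

Consider the $1$-form $\theta_w=\owp(w,\cdot)$ on the vector space $T_X\T$ and the $1$-form $\theta'_\lambda=\oml(\lambda,\cdot)$ on $W(\tau)$. Their exterior derivatives are the constant forms $2\owp$ and $2\oml$. The map $e_X$ is Lipschitz on $V(\tau)$, and its derivative at almost every point is $u\mapsto\dot e_u(X)$. Thus Equation~\eqref{eq: first bracket} says that $e_X^*\theta=\theta'$ almost everywhere. By Lemma~\ref{lemma: pullback}, $e_X^*\owp=\oml$ almost everywhere.

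It follows that for almost every $\lambda$, Equation~\eqref{eq: second bracket} holds on a countable dense subset of $\T$. The fields $\dot e_u$ are continuous, so it holds on all of $\T$.
\end{proof}

We call a generic lamination \emph{regular} if it satisfies Equations~\eqref{eq: derivative}, \eqref{eq: first bracket} and~\eqref{eq: second bracket}. The regular laminations form a set of full measure, invariant under scaling and under $\Mod$.

\begin{corollary}
\label{corollary: Liouville}
For every $X$, the map $e_X$ sends $\mml$ to the symplectic volume of $T_X\T$. The map $\T\times\ML\to T^*\T$, $(X,\lambda)\mapsto d_X\ell_\lambda$, sends $\mwp\times\mml$ to $\Lambda$.
\end{corollary}

\begin{proof}
The map $e_X$ is a Lipschitz bijection. By Equation~\eqref{eq: second bracket}, its Jacobian with respect to the symplectic volumes is $1$ almost everywhere. The first statement now follows from the area formula. In Fenchel--Nielsen coordinates $x$ we have $\mwp=dx$, and the map $w\mapsto\owp(w,\cdot)$ sends the symplectic volume of $T_X\T$ to $dp$. The second statement follows by Fubini's theorem.
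\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: symplectic}]
The assertions about $e_X$ have been proved. By Corollary~\ref{corollary: Liouville} and Equation~\eqref{eq: conorm}, for every Borel set $U\subset\T$,
$$
\kappa\vol_{Th}(U)=(\mwp\times\mml)\big(\{(X,\lambda) \mid X\in U,\ \ell_\lambda(X)\leqslant1\}\big)=\int_UB\,d\mwp .
$$

It remains to treat $E_X$. We work in global coordinates on $\T$. The vector $e_\lambda(Y)$ is locally Lipschitz in $(Y,\lambda)$, by Theorem~\ref{theorem: earthquakes}(1) and Corollary~\ref{corollary: differentiable}. For $\lambda$ in a bounded set, the trajectories $E_X(s\lambda)$, $0\leqslant s\leqslant1$, stay in a compact set. By Gronwall's inequality, $E_X$ is locally Lipschitz.

Let $\lambda$ be regular, let $\phi^s$ be the flow of $e_\lambda$, and put $Y_s=\phi^s(X)$. The difference $\Delta_s=E_X(s(\lambda+u))-Y_s$ is $O(\|u\|)$, so
$$
\frac{d}{ds}\Delta_s=De_\lambda(Y_s)\Delta_s+\dot e_u(Y_s)+o(\|u\|)
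$$
uniformly in $s\in[0,1]$. By variation of constants, $E_X$ is differentiable at $\lambda$ and
$$
D_\lambda E_X(u)=\int_0^1D\phi^{1-s}\big(\dot e_u(Y_s)\big)\,ds .
$$
By Equation~\eqref{eq: first bracket}, the function $d\dot\ell_u(e_\lambda)=\oml(u,\lambda)$ is constant on $\T$. Hence $\phi^s$ changes $\dot\ell_u$ only by an additive constant. Since $\phi^s$ is symplectic, it preserves the field $\dot e_u$. The integrand is therefore constant, and
$$
D_\lambda E_X(u)=\dot e_u(E_X(\lambda)).
$$
Equation~\eqref{eq: second bracket} now shows that $E_X^*\owp=\oml$ at $\lambda$. As $E_X$ is a locally Lipschitz bijection, the area formula shows that it sends $\mml$ to $\mwp$.
\end{proof}

We finish with a lemma for Sections~\ref{section: Hamilton} and~\ref{section: comparison}. For a regular $\lambda$ and a chart $\tau$ at $\lambda$, define
$$
\sigma_\lambda\colon\T\to W(\tau)^*,\qquad \sigma_\lambda(X)(u)=\dot\ell_u(X).
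$$
We identify $W(\tau)$ and $W(\tau)^*$ with $\RR^h$ by means of a symplectic basis $u_1,\dots,u_h$ of $W(\tau)$. The lemma is a version of the theorem of S\"ozen and Bonahon \cite{SB01} for regular laminations.

\begin{lemma}
\label{lemma: sigma}
The map $\sigma_\lambda$ is a $C^1$ local diffeomorphism whose Jacobian with respect to $\mwp$ is $1$. The functional $\sigma_\lambda(X)$ is the derivative of $i(F_\lambda(X),\cdot)$ at $\lambda$.
\end{lemma}

\begin{proof}
The components of $\sigma_\lambda$ are the functions $\dot\ell_{u_j}$. By Equation~\eqref{eq: second bracket}, their Hamiltonian vector fields form a symplectic basis at every point. This proves the first statement. By Theorem~\ref{theorem: horocyclic}, the function $\mu\mapsto\ell_\mu(X)-i(F_\lambda(X),\mu)$ is non-negative and vanishes at $\lambda$. It is differentiable there by Lemma~\ref{lemma: periods}(1), so its derivative is zero.
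\end{proof}

\section{Volume of balls}
\label{section: balls}

In this section $S$ is closed and $X\in\T$ is fixed. Constants may depend on $X$. We prove Theorem~\ref{theorem: balls} using four known results.

The first is the estimate for lengths after an earthquake (\cite{BS09}, Lemma 7.1): for every curve $\gamma$,
\begin{equation}
\label{eq: quake length}
|\ell_\gamma(E_X(\lambda))-i(\lambda,\gamma)|\leqslant\ell_\gamma(X).
\end{equation}
The second is Theorem 1.1 of \cite{RS19}. If $N_R(Y)=\#\{\phi\in\Mod \mid \phi Y\in\Ball(X,R)\}$, then there is a constant $c_X$ such that
\begin{equation}
\label{eq: orbit count}
\lim_{R\to\infty}e^{-hR}N_R(Y)=c_XB(Y)\quad\text{for all }Y\in\T.
\end{equation}

For the remaining two, let $P=(\alpha_1,\dots,\alpha_\xi)$ be a pants decomposition with Fenchel--Nielsen coordinates $(y_j,s_j)$. Say that $P$ is \emph{short} on $Y$ if all $y_j$ are at most the Bers constant. Every $Y$ has a short decomposition, and it contains all sufficiently short curves of $Y$. If $P$ is short on $Y$, the upper bound of Arana-Herrera and Athreya \cite{AA20} gives
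\begin{equation}
\label{eq: B bound}
1+B(Y)\leqslant C\prod_{j}\frac{1}{y_j\Log(1/y_j)}.
\end{equation}
In particular, $B$ and $B^2$ are integrable over $\M$. Finally, for every curve $\gamma$ crossing $\alpha_j$ there is a real number $t=t(\gamma,P,j)$ such that, whenever $P$ is short on $Y$,
\begin{equation}
\label{eq: twist}
\ell_\gamma(Y)\geqslant c\,i(\gamma,\alpha_j)\big(\Log(1/y_j)+|s_j+ty_j|\big),
\end{equation}
where $c$ depends only on $S$. This is the standard lower bound for length by collar width and twisting (\cite{CRS08}, Section 7), since the twisting number of $\gamma$ about $\alpha_j$ equals $s_j/y_j+t$ up to a bounded error (\cite{Min96}, Lemma 3.5).

The following count is a form of Lemma 5.1 in \cite{Mir16}.

\begin{claim}
\label{claim: pants}
For all $r_1,\dots,r_\xi>0$, at most $C\prod r_j^2$ ordered pants decompositions satisfy $\ell_{\alpha_j}(X)\leqslant r_j$ for every $j$.
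\end{claim}

\begin{proof}
It is enough to count in the orbit of one decomposition $P_0$. Choose a non-empty open set $U\subset\Ball(X,\log2)$ that embeds in $\M$. If $\phi^{-1}P_0$ satisfies the inequalities, then $\phi U$ lies in the region $\{y_j\leqslant2r_j\}$, in the coordinates of $P_0$. The quotient of this region by the Dehn twists about $P_0$ has volume $\prod 2r_j^2$. Sets $\phi U$ that correspond to distinct decompositions embed disjointly in the quotient, and each has volume $\mwp(U)$.
\end{proof}

Let $\T_{<\delta}$ be the set of surfaces with a curve shorter than $\delta$. We show that it carries little of the volume of a large ball.

\begin{lemma}
\label{lemma: thin}
We have
$$
\lim_{\delta\to0}\ \sup_{R\geqslant0}\ e^{-hR}\int_{\Ball(X,R)\cap\T_{<\delta}}(1+B)\,d\mwp=0 .
$$
\end{lemma}

\begin{proof}
Put $L=e^R$. For an ordered pants decomposition $P$, let $l_j=\ell_{\alpha_j}(X)$, and let $\Omega_P$ be the set of points of $\Ball(X,R)$ on which $P$ is short.

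Fix a finite filling collection of curves. For each $j$ it contains a curve $\gamma$ with $i(\gamma,\alpha_j)\geqslant c\,l_j$, and $\ell_\gamma(Y)\leqslant CL$ on $\Ball(X,R)$. By Equation~\eqref{eq: twist}, there is a constant $C_0$, and there are numbers $t_j$ depending on $P$, such that on $\Omega_P$
\begin{equation}
\label{eq: box}
\Log(1/y_j)\leqslant C_0L/l_j,\qquad |s_j+t_jy_j|\leqslant C_0L/l_j .
\end{equation}
If $\Omega_P$ is non-empty, we can thus define integers $k_j\geqslant0$ by $2^{k_j}\leqslant C_0L/l_j<2^{k_j+1}$. Integrating Equation~\eqref{eq: B bound} over the region \eqref{eq: box}, first in the twists and then in the lengths, we get
$$
\int_{\Omega_P}(1+B)\,d\mwp\leqslant C\prod_j2^{k_j}(k_j+1).
$$
By Claim~\ref{claim: pants}, at most $CL^h\prod4^{-k_j}$ decompositions have given $k_1,\dots,k_\xi$. Together they contribute at most
$$
CL^h\prod_j2^{-k_j}(k_j+1).
$$
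If $\delta$ is small and $\Omega_P$ meets $\T_{<\delta}$, then $y_j<\delta$ for some $j$ at some point of $\Omega_P$. By Equation~\eqref{eq: box}, $2^{k_j+1}>\Log(1/\delta)$ for this $j$. Hence the supremum in the statement is bounded by a tail of the convergent series $C\sum_{k_1,\dots,k_\xi}\prod_j2^{-k_j}(k_j+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: balls}]
Divide Equation~\eqref{eq: quake length} by $\ell_\gamma(X)$ and take suprema over $\gamma$. This gives
$$
\big|e^{d_{Th}(X,E_X(\lambda))}-D_X(\lambda)\big|\leqslant1 .
$$
Hence $E_X^{-1}(\Ball(X,R))$ contains $\{D_X\leqslant e^R-1\}$ and is contained in $\{D_X\leqslant e^R+1\}$. Equation~\eqref{eq: WP ball} follows from Theorem~\ref{theorem: symplectic} and the homogeneity of $\mml$.

Let $f$ be either $1$ or $B$. Folding the ball into moduli space gives
$$
e^{-hR}\int_{\Ball(X,R)}f\,d\mwp=\int_\M e^{-hR}N_R\,f\,d\mwp .
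$$
On a compact subset of $\M$, the triangle inequality gives $N_R(Y)\leqslant N_{R+C}(X)$. Thus the convergence in Equation~\eqref{eq: orbit count} is bounded there. Together with Lemma~\ref{lemma: thin}, this shows that the integral tends to $c_X\int_\M Bf\,d\mwp$. Taking $f=1$ and comparing with Equation~\eqref{eq: WP ball}, we find $c_X=A(X)/\int_\M B\,d\mwp$. Taking $f=B$ and applying Theorem~\ref{theorem: symplectic} gives the stated limit.
\end{proof}

\section{Hamilton's equations}
\label{section: Hamilton}

In this section we write $H=H_{Th}$ and solve the associated equations of motion. For a covector $z$ at $X$, let $\lambda(z)$ be the lamination with $z=d_X\ell_{\lambda(z)}$.

\begin{claim}
\label{claim: inverse}
The maps $z\mapsto\lambda(z)$ and $H$ are locally Lipschitz on $T^*\T$.
\end{claim}

\begin{proof}
Let $X$ range over a compact coordinate ball. By Corollary~\ref{corollary: differentiable} and Equation~\eqref{eq: second bracket}, the homeomorphisms $\lambda\mapsto d_X\ell_\lambda$ of $\RR^h$ are uniformly Lipschitz, with Jacobians uniformly bounded below almost everywhere. By Lemma~\ref{lemma: inverse}, their inverses are uniformly Lipschitz. If $p=d_X\ell_\lambda$ and $p'=d_{X'}\ell_{\lambda'}$ lie in a compact set, then Theorem~\ref{theorem: earthquakes}(1) gives
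$$
|\lambda-\lambda'|\leqslant C|d_X\ell_\lambda-d_X\ell_{\lambda'}|\leqslant C\big(|p-p'|+|X-X'|\big).
$$
The statement about $H$ follows from Equation~\eqref{eq: conorm}.
\end{proof}

Where $H$ is differentiable, its Hamiltonian vector is $(\partial_pH,-\partial_xH)$. Following Clarke \cite{Cla83}, let $\mathcal{H}(z)$ be the convex hull of all limits of these vectors along sequences tending to $z$. A \emph{solution of Hamilton's equations} is a locally Lipschitz curve with $z'(t)\in\mathcal{H}(z(t))$ for almost every $t$. The sets $\mathcal{H}(z)$ are non-empty, compact, convex and upper semicontinuous in $z$. Hence through every point there is a solution defined on an open interval (\cite{AC84}, Chapter 2).

\begin{lemma}
\label{lemma: solutions}
Let $z(t)$ be a solution with $z(0)=d_{X_0}\log\ell_\lambda$, and let $X_t$ be its projection to $\T$. Then $z(t)=d_{X_t}\log\ell_\lambda$ for all $t$, and for $s\leqslant t$,
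$$
d_{Th}(X_s,X_t)=\log\frac{\ell_\lambda(X_t)}{\ell_\lambda(X_s)}=t-s .
$$
\end{lemma}

\begin{proof}
Away from the zero section, consider the locally Lipschitz map $I(z)=\big(H(z),\lambda(z)/|\lambda(z)|\big)$. Its level set $\mathcal{L}_z$ through $z$ is the graph of the closed form $H(z)\,d\log\ell_{\lambda(z)}$. This is a smooth Lagrangian submanifold. By Theorem~\ref{theorem: earthquakes}(1), the space $T_z\mathcal{L}_z$ depends continuously on $z$.

Suppose that $H$ is differentiable at $z$. Since $H$ is constant on $\mathcal{L}_z$, its Hamiltonian vector $\zeta$ is symplectically orthogonal to $T_z\mathcal{L}_z$, and so belongs to it. On each fiber, $H$ is the support function of the unit ball of $\|\cdot\|_{Th}$. Writing $v=\partial_pH$ for the projection of $\zeta$ to $T\T$, we therefore have
$$
\zeta\in T_z\mathcal{L}_z,\qquad \|v\|_{Th}\leqslant1,\qquad z(v)=H(z).
$$
These conditions are closed in $(z,\zeta)$ and convex in $\zeta$. Hence they hold for every $z\neq0$ and every $\zeta\in\mathcal{H}(z)$.

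For almost every $t$, the point $z(t+\epsilon)$ is thus within $o(\epsilon)$ of $\mathcal{L}_{z(t)}$. The locally Lipschitz function $I(z(t))$ has zero derivative almost everywhere, so it is constant. This proves the first statement. The other two conditions now read $\|X_t'\|_{Th}\leqslant1$ and $\frac{d}{dt}\log\ell_\lambda(X_t)=1$. By Equation~\eqref{eq: metric}, they imply the second statement.
\end{proof}

\begin{proposition}
\label{proposition: uniqueness}
Let $\lambda$ be regular and $X\in\T$. Exactly one solution defined on $\RR$ has initial value $d_X\log\ell_\lambda$. Its projection is the stretch line through $X$ along $\lambda$.
\end{proposition}

\begin{proof}
Let $X_t$ be the projection of a solution with this initial value, defined on any interval. By Lemma~\ref{lemma: solutions}, for $s\leqslant t$ the function $\mu\mapsto e^{t-s}\ell_\mu(X_s)-\ell_\mu(X_t)$ is non-negative and vanishes at $\lambda$. Its derivative at $\lambda$ is zero, so
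$$
\sigma_\lambda(X_t)=e^t\sigma_\lambda(X).
$$
By Lemma~\ref{lemma: sigma}, the stretch line satisfies the same equation, and $\sigma_\lambda$ is a local homeomorphism. By uniqueness of path lifting, $X_t$ is a part of the stretch line. Together with Lemma~\ref{lemma: solutions}, this proves uniqueness.

Now lift the whole stretch line to $T^*\T$ by the form $d\log\ell_\lambda$. A local solution passes through each point of the lift, and by the previous paragraph it coincides with the lift. Hence the lift is a solution defined on $\RR$.
\end{proof}

We denote the resulting flow by $G^t$. It is defined on the unit covectors $z$ with $\lambda(z)$ regular. By Corollary~\ref{corollary: Liouville} and the scale invariance of regularity, these have full $\Lambda^1_{Th}$-measure. If $\ell_\lambda(X)=1$ and $X_t$ is the stretch line, then
\begin{equation}
\label{eq: flow}
G^t(d_X\ell_\lambda)=d_{X_t}\ell_{e^{-t}\lambda}.
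\end{equation}

\section{Comparison with the Teichm\"uller metric}
\label{section: comparison}

In this section we prove Theorems~\ref{theorem: flow} and~\ref{theorem: main}. For generic $\lambda$, let $f_\lambda=V_\lambda^{-1}\circ F_\lambda$, a homeomorphism of $\T$. We regard Mirzakhani's map \cite{Mir08b} as a transformation of the cotangent bundle:
$$
\Theta(d_X\ell_\lambda)=q(f_\lambda(X),\lambda).
$$
The right-hand side is the differential with horizontal foliation $\lambda$ and vertical foliation $F_\lambda(X)$. By Corollary~\ref{corollary: Liouville} and Lemma~\ref{lemma: periods}, $\Theta$ is a $\Mod$-equivariant Borel bijection between two subsets of $T^*\T$ of full measure. Since $i(F_\lambda(X),\lambda)=\ell_\lambda(X)$, we have
\begin{equation}
\label{eq: norms agree}
H_{Teich}\circ\Theta=H_{Th}.
\end{equation}
We need the effect of $\Theta$ on $\Lambda$ with its exact constant. For a regular $\lambda$ and a chart $\tau$ at $\lambda$, let $\sigma'_\lambda(Y)\in W(\tau)^*$ be the derivative of $\mu\mapsto\frac12\Ext_\mu(Y)$ at $\lambda$. By Lemma~\ref{lemma: periods}(2), the map $\sigma'_\lambda$ is smooth.

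\begin{claim}
\label{claim: same derivative}
We have $\sigma_\lambda=\sigma'_\lambda\circ f_\lambda$.
\end{claim}

\begin{proof}
Let $Y=f_\lambda(X)$ and $\eta=F_\lambda(X)=V_\lambda(Y)$. By parts (1) and (3) of Theorem~\ref{theorem: differentials}, the function
$$
\mu\mapsto\tfrac12\Ext_\mu(Y)+\tfrac12\Ext_\eta(Y)-i(\eta,\mu)
$$
is non-negative and vanishes at $\lambda$. Hence $\sigma'_\lambda(Y)$ is the derivative of $i(\eta,\cdot)$ at $\lambda$. By Lemma~\ref{lemma: sigma}, so is $\sigma_\lambda(X)$.
\end{proof}

\begin{proposition}
\label{proposition: Theta}
The map $\Theta$ preserves $\Lambda$.
\end{proposition}

\begin{proof}
Use Fenchel--Nielsen coordinates $x$ on $\T$ and symplectic linear coordinates $u$ on $W(\tau)$, so that $\mwp=dx$ and $\mml=du$. For generic $\lambda$, put
$$
J(Y,\lambda)=\left|\det\left(\frac12\,\frac{\partial^2\Ext}{\partial x_j\,\partial u_k}(Y,\lambda)\right)\right|.
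$$
By Theorem~\ref{theorem: differentials}(2), this is the Jacobian of the map $q$. By Lemma~\ref{lemma: periods}, $q$ therefore sends $J\cdot(\mwp\times\mml)$ to $\Lambda$. Since mixed partial derivatives commute, $J(\cdot,\lambda)$ is also the Jacobian of $\sigma'_\lambda$.

Let $\lambda$ be regular and let $U\subset\T$ be a Borel set. We apply Equation~\eqref{eq: area formula} to $\sigma_\lambda$, which has Jacobian $1$, and to $\sigma'_\lambda$. With Claim~\ref{claim: same derivative}, this gives
$$
\mwp(U)=\int\#\big(U\cap\sigma_\lambda^{-1}(p)\big)\,dp
=\int\#\big(f_\lambda(U)\cap(\sigma'_\lambda)^{-1}(p)\big)\,dp
=\int_{f_\lambda(U)}J(\cdot,\lambda)\,d\mwp .
$$
Integrating over $\lambda$, we see that $(X,\lambda)\mapsto(f_\lambda(X),\lambda)$ sends $\mwp\times\mml$ to $J\cdot(\mwp\times\mml)$. The proposition now follows from Corollary~\ref{corollary: Liouville}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: flow}]
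The first two statements are Lemma~\ref{lemma: solutions} and Proposition~\ref{proposition: uniqueness}. By Equation~\eqref{eq: norms agree}, $\Theta$ maps the unit cotangent bundle of the Thurston metric to that of the Teichm\"uller metric. By Equation~\eqref{eq: flow}, the flow $G^t$ multiplies $\lambda$ by $e^{-t}$ and the horocyclic foliation by $e^t$. Hence $\Theta\circ G^t=g^t\circ\Theta$.

It remains to compare the Liouville measures. Multiplying a covector $d_X\ell_\lambda$ by $r>0$ multiplies $\lambda$ by $r$ and does not change $F_\lambda(X)$. Multiplying a quadratic differential by $r$ multiplies both of its foliations by $\sqrt r$. Thus $\Theta(rz)=r\,g^{t(r)}\Theta(z)$, where $t(r)=-\frac12\log r$. Let $Z$ be a Borel set of unit covectors in the domain of $\Theta$. By Proposition~\ref{proposition: Theta} and the invariance of $\Lambda^1_{Teich}$ under $g^t$,
$$
\Lambda^1_{Th}(Z)=\Lambda\big(\{\Theta(rz) \mid z\in Z,\ 0<r\leqslant1\}\big)=\int_0^1\Lambda^1_{Teich}\big(g^{t(r)}\Theta(Z)\big)\,d(r^h)=\Lambda^1_{Teich}(\Theta(Z)).
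$$
So $\Theta$ is a $\Mod$-equivariant isomorphism of measure-preserving flows, and the theorem follows.
\end{proof}

We can now compute the volume of moduli space.

\begin{proof}[Proof of Theorem~\ref{theorem: main}]
By Proposition~\ref{proposition: Theta} and Equation~\eqref{eq: norms agree}, $\Theta$ is an equivariant measure-preserving bijection from $\{H_{Th}\leqslant1\}$ to $\{H_{Teich}\leqslant1\}$, up to null sets. It takes a measurable fundamental domain for the action of $\Mod$ on the first set to one for the second. All fundamental domains of a measure-preserving action have the same measure, so $\vol_{Th}(\M)=\vol_{Teich}(\M)$.

The measure $\mml$ is $2^{2g-3+n}$ times the measure on $\ML$ normalized by the lattice of multicurves \cite{MT19}, \cite{Ara20}. Hence $\int_\M B\,d\mwp=2^{2g-3+n}\,b_{g,n}$, where $b_{g,n}$ is Mirzakhani's constant \cite{Mir08a}, that is, the same integral for the lattice normalization. By Theorem~\ref{theorem: symplectic},
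$$
\vol_{Th}(\M)=\frac{\xi!}{\pi^\xi}\,2^{2g-3+n}\,b_{g,n}.
$$
Delecroix, Goujard, Zograf and Zorich \cite{DGZZ21} proved that
$$
\Vol\mathcal{Q}_{g,n}=2\,(6g-6+2n)\,(4g-4+n)!\,2^{4g-3+n}\,b_{g,n}.
$$
Eliminating $b_{g,n}$ gives the formula in the statement. In genus zero, $\Vol\mathcal{Q}_{0,n}=2^{5-n}\pi^{2n-6}$ by \cite{AEZ16}, and the formula becomes $(\pi/2)^{n-3}$.
\end{proof}

\section{Appendix}

We prove the two standard facts about Lipschitz maps that were used above.

\subsection{Pullback Lemma}

\begin{lemma}
\label{lemma: pullback}
Let $U\subset\RR^h$ be open and let $\Phi\colon U\to\RR^h$ be Lipschitz. Let $\theta$ and $\theta'$ be smooth $1$-forms on $\RR^h$ and on $U$, respectively. If $\Phi^*\theta=\theta'$ almost everywhere, then $\Phi^*d\theta=d\theta'$ almost everywhere.
\end{lemma}

\begin{proof}
The statement is local. Let $\Phi_k$ be mollifications of $\Phi$. They converge uniformly to $\Phi$, and their derivatives are uniformly bounded and converge to $D\Phi$ almost everywhere. Hence $\Phi_k^*\theta\to\theta'$ and $\Phi_k^*d\theta\to\Phi^*d\theta$ in $L^1_{loc}$. Passing to the limit in $d(\Phi_k^*\theta)=\Phi_k^*d\theta$ in the sense of distributions proves the lemma.
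\end{proof}

\subsection{Inverse Map Lemma}

\begin{lemma}
\label{lemma: inverse}
Let $h\geqslant2$, and let $\Phi$ be an $L$-Lipschitz homeomorphism of $\RR^h$ with $|\det D\Phi|\geqslant c>0$ almost everywhere. Then $\Phi^{-1}$ is $(L^{h-1}/c)$-Lipschitz.
\end{lemma}

\begin{proof}
We have $\|D\Phi\|^h\leqslant(L^h/c)\,|\det D\Phi|$ almost everywhere, so $\Phi$ is quasiconformal. Its inverse is then quasiconformal, and in particular absolutely continuous on almost every line parallel to a coordinate axis \cite{Vai71}. Since $\Phi$ takes null sets to null sets, almost every point is the image of a point where $\Phi$ is differentiable and $|\det D\Phi|\geqslant c$. At such a point $\Phi^{-1}$ is differentiable, and its derivative has norm at most $L^{h-1}/c$. A continuous map with these two properties is $(L^{h-1}/c)$-Lipschitz.
\end{proof}

\begin{thebibliography}{ABEM12}

\bibitem[AT04]{AT04}
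J. C. \'Alvarez Paiva, A. Thompson,
{\em Volumes on normed and Finsler spaces},
A sampler of Riemann--Finsler geometry, MSRI Publ. 50 (2004), 1--48.

\bibitem[Ara20]{Ara20}
F. Arana-Herrera,
{\em Counting square-tiled surfaces with prescribed real and imaginary foliations and connections to Mirzakhani's asymptotics for simple closed hyperbolic geodesics},
J. Mod. Dyn. 16 (2020), 81--107.

\bibitem[AA20]{AA20}
F. Arana-Herrera, J. Athreya,
{\em Square-integrability of the Mirzakhani function and statistics of simple closed geodesics on hyperbolic surfaces},
Forum Math. Sigma 8 (2020), e9.

\bibitem[ABEM12]{ABEM12}
J. Athreya, A. Bufetov, A. Eskin, M. Mirzakhani,
{\em Lattice point asymptotics and volume growth on Teichm\"uller space},
Duke Math. J. 161 (2012), 1055--1111.

\bibitem[AEZ16]{AEZ16}
J. Athreya, A. Eskin, A. Zorich,
{\em Right-angled billiards and volumes of moduli spaces of quadratic differentials on $\mathbb{C}P^1$},
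Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 1311--1386.

\bibitem[AC84]{AC84}
J.-P. Aubin, A. Cellina,
{\em Differential Inclusions},
Springer, 1984.

\bibitem[Bon97]{Bon97}
F. Bonahon,
{\em Geodesic laminations with transverse H\"older distributions},
Ann. Sci. \'Ec. Norm. Sup\'er. 30 (1997), 205--240.

\bibitem[Bon98]{Bon98}
F. Bonahon,
{\em Variations of the boundary geometry of 3-dimensional hyperbolic convex cores},
J. Differential Geom. 50 (1998), 1--24.

\bibitem[BS09]{BS09}
F. Bonsante, J.-M. Schlenker,
{\em AdS manifolds with particles and earthquakes on singular surfaces},
Geom. Funct. Anal. 19 (2009), 41--82.

\bibitem[CF24]{CF24}
A. Calderon, J. Farre,
{\em Shear-shape cocycles for measured laminations and ergodic theory of the earthquake flow},
Geom. Topol. 28 (2024), 1995--2124.

\bibitem[CRS08]{CRS08}
Y. Choi, K. Rafi, C. Series,
{\em Lines of minima and Teichm\"uller geodesics},
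Geom. Funct. Anal. 18 (2008), 698--754.

\bibitem[Cla83]{Cla83}
F. Clarke,
{\em Optimization and Nonsmooth Analysis},
Wiley, 1983.

\bibitem[DGZZ21]{DGZZ21}
V. Delecroix, \'E. Goujard, P. Zograf, A. Zorich,
{\em Masur--Veech volumes, frequencies of simple closed geodesics, and intersection numbers of moduli spaces of curves},
Duke Math. J. 170 (2021), 2633--2718.

\bibitem[DDM14]{DDM14}
S. Dowdall, M. Duchin, H. Masur,
{\em Statistical hyperbolicity in Teichm\"uller space},
Geom. Funct. Anal. 24 (2014), 748--795.

\bibitem[EG92]{EG92}
L. Evans, R. Gariepy,
{\em Measure Theory and Fine Properties of Functions},
CRC Press, 1992.

\bibitem[Gar84]{Gar84}
F. Gardiner,
{\em Measured foliations and the minimal norm property for quadratic differentials},
Acta Math. 152 (1984), 57--76.

\bibitem[GM91]{GM91}
F. Gardiner, H. Masur,
{\em Extremal length geometry of Teichm\"uller space},
Complex Variables Theory Appl. 16 (1991), 209--237.

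\bibitem[HOPP24]{HOPP24}
Y. Huang, K. Ohshika, H. Pan, A. Papadopoulos,
{\em The earthquake metric on Teichm\"uller space},
{\tt arXiv:2404.19515}, (2024).

\bibitem[HM79]{HM79}
J. Hubbard, H. Masur,
{\em Quadratic differentials and foliations},
Acta Math. 142 (1979), 221--274.

\bibitem[Ker83]{Ker83}
S. Kerckhoff,
{\em The Nielsen realization problem},
Ann. of Math. 117 (1983), 235--265.

\bibitem[Ker85]{Ker85}
S. Kerckhoff,
{\em Earthquakes are analytic},
Comment. Math. Helv. 60 (1985), 17--30.

\bibitem[LS04]{LS04}
F. Luo, R. Stong,
{\em Dehn--Thurston coordinates for curves on surfaces},
Comm. Anal. Geom. 12 (2004), 1--41.

\bibitem[Mas82]{Mas82}
H. Masur,
{\em Interval exchange transformations and measured foliations},
Ann. of Math. 115 (1982), 169--200.

\bibitem[Mas95]{Mas95}
H. Masur,
{\em The Teichm\"uller flow is Hamiltonian},
Proc. Amer. Math. Soc. 123 (1995), 3739--3747.

\bibitem[Min93]{Min93}
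Y. Minsky,
{\em Teichm\"uller geodesics and ends of hyperbolic 3-manifolds},
Topology 32 (1993), 625--647.

\bibitem[Min96]{Min96}
Y. Minsky,
{\em Extremal length estimates and product regions in Teichm\"uller space},
Duke Math. J. 83 (1996), 249--286.

\bibitem[Mir08a]{Mir08a}
M. Mirzakhani,
{\em Growth of the number of simple closed geodesics on hyperbolic surfaces},
Ann. of Math. 168 (2008), 97--125.

\bibitem[Mir08b]{Mir08b}
M. Mirzakhani,
{\em Ergodic theory of the earthquake flow},
Int. Math. Res. Not. (2008), Art. ID rnm116.

\bibitem[Mir16]{Mir16}
M. Mirzakhani,
{\em Counting mapping class group orbits on hyperbolic surfaces},
{\tt arXiv:1601.03342}, (2016).

\bibitem[MT19]{MT19}
L. Monin, V. Telpukhovskiy,
{\em On normalizations of Thurston measure on the space of measured laminations},
{\tt arXiv:1902.04533}, (2019).

\bibitem[PW22]{PW22}
H. Pan, M. Wolf,
{\em Ray structures on Teichm\"uller space},
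{\tt arXiv:2206.01371}, (2022).

\bibitem[Pap91]{Pap91}
A. Papadopoulos,
{\em On Thurston's boundary of Teichm\"uller space and the extension of earthquakes},
Topology Appl. 41 (1991), 147--177.

\bibitem[PP93]{PP93}
A. Papadopoulos, R. Penner,
{\em The Weil--Petersson symplectic structure at Thurston's boundary},
Trans. Amer. Math. Soc. 335 (1993), 891--904.

\bibitem[PH92]{PH92}
R. Penner, J. Harer,
{\em Combinatorics of Train Tracks},
Princeton University Press, 1992.

\bibitem[RS19]{RS19}
K. Rafi, J. Souto,
{\em Geodesic currents and counting problems},
Geom. Funct. Anal. 29 (2019), 871--889.

\bibitem[SB01]{SB01}
Y. S\"ozen, F. Bonahon,
{\em The Weil--Petersson and Thurston symplectic forms},
Duke Math. J. 108 (2001), 581--597.

\bibitem[Su16]{Su16}
W. Su,
{\em Problems on the Thurston metric},
Handbook of Teichm\"uller Theory, Volume V, EMS Publishing House, 2016.

\bibitem[Thu86]{Th86}
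W. Thurston,
{\em Minimal stretch maps between hyperbolic surfaces},
{\tt arXiv:math/9801039}, (1986).

\bibitem[V\"ai71]{Vai71}
J. V\"ais\"al\"a,
{\em Lectures on $n$-Dimensional Quasiconformal Mappings},
Lecture Notes in Math. 229, Springer, 1971.

\bibitem[Vee86]{Vee86}
W. Veech,
{\em The Teichm\"uller geodesic flow},
Ann. of Math. 124 (1986), 441--530.

\bibitem[Wol79]{Wol79}
S. Wolpert,
{\em The length spectra as moduli for compact Riemann surfaces},
Ann. of Math. 109 (1979), 323--351.

\bibitem[Wol83]{Wol83}
S. Wolpert,
{\em On the symplectic geometry of deformations of a hyperbolic surface},
Ann. of Math. 117 (1983), 207--234.

\bibitem[Wri18]{Wri18}
A. Wright,
{\em Mirzakhani's work on earthquake flow},
{\tt arXiv:1810.07571}, (2018).

\end{thebibliography}

\end{document}
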